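\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{define}[lem]{Definition}
\numberwithin{equation}{section}
\newcommand{\tw}{\operatorname{tw}}
\newcommand{\mna}{m^{\mathrm{na}}}
\newcommand{\CC}{\mathcal C}
\newcommand{\EL}{\mathcal{EL}}
\newcommand{\TT}{\mathcal T}
\newcommand{\HH}{\mathbf H}

\begin{document}
\title{Divergent sequences of Kleinian groups with incompressible ends}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
One would like to read from the end invariants of a sequence of Kleinian groups whether it has a convergent subsequence. We give a necessary and sufficient condition for this, valid for every pared $3$--manifold with incompressible boundary. As an application, we determine exactly which points of the Thurston compactification force a sequence to diverge.
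\end{abstract}
\maketitle

\section{Introduction}

A hyperbolic $3$--manifold with finitely generated fundamental group is determined by its topological type and its end invariants. In the interior of the deformation space these are the conformal structures at infinity of the Ahlfors--Bers theory. In general they also record cusps and ending laminations \cite{Mi2,BCM}. End invariants do not vary continuously, however, so this classification does not tell us which sequences converge.

Sufficient conditions for convergence have a long history, surveyed by Lecuire \cite{Le}. Thurston proved the compactness of the deformation space of an acylindrical manifold \cite{Th1} and the double limit theorem \cite{Th2}. These were extended to incompressible boundary by Ohshika \cite{Oh1}, and to compressible boundary by Kim--Lecuire--Ohshika \cite{KLO}. The work on divergence has concentrated on surface groups. Ohshika \cite{Oh2} proved that a sequence of surface groups diverges if its two end invariants tend to maximal connected projective laminations with the same support. Ito \cite{It} found a complete criterion for punctured torus groups, and Ohshika \cite{Oh3} treated limit laminations which are not maximal. Finally, Brock--Bromberg--Canary--Lecuire \cite{BBCL} characterized the convergent sequences of surface groups by means of subsurface projections.

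For other manifolds, this last theorem can be applied to the boundary subgroups, as is done in \cite{BBCLM} near quasi-conformally rigid points. But only one of the two end invariants of a boundary subgroup is given to us; the other comes from the skinning map. The purpose of this paper is to give a necessary and sufficient condition in terms of the given end invariants alone, for every pared manifold $(M,P)$ with incompressible boundary. Accidental parabolics and degenerate ends are allowed. To our knowledge, no such condition was known outside the cases of $I$--bundles and acylindrical manifolds.

Our main theorem, Theorem \ref{main}, reads as follows. Say that a curve on the boundary \emph{degenerates} if it becomes short in the end invariants, or if the end invariants have larger and larger projections to subsurfaces which it bounds, its own annulus included. Up to passing to subsequences, the groups converge exactly when two things happen. First, every degenerating curve is primitive in $\pi_1(M)$ and is not homotopic into $P$. Secondly, whenever several degenerating curves are homotopic in $M$, they degenerate by twisting only, and the amounts of twisting are, up to bounded error, integer multiples $w_1s_n,\dots,w_ks_n$ of one sequence, with
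\[ w_1+\dots+w_k=1. \]
When $M$ is an $I$--bundle, the situation of \cite{Oh2} must also be excluded.

To see what this means, let $M$ be a book of $I$--bundles with three pages attached along longitudes of a solid torus. The binding is homotopic to three curves on $\partial M$. Twist a fixed conformal structure $a_1n$, $a_2n$ and $a_3n$ times about them, where $(a_1,a_2,a_3)\ne(0,0,0)$. The resulting groups have a convergent subsequence if and only if $a_1+a_2+a_3$ is non-zero and divides every $a_j$. Thus $(1,1,-1)$ converges, while $(1,1,0)$ and $(2,2,-1)$ diverge. The convergent cases are of the kind discovered by Anderson--Canary \cite{AC}.

In the last section we return to the setting of \cite{Oh2}. We determine, for every $(M,P)$ as above, the exact set of points of the Thurston compactification which force divergence (Corollary \ref{thurston}).

The proof of necessity uses the necessity half of \cite{BBCL}, whose wrapping numbers are the model for our $w_j$. The proof of sufficiency does not use \cite{BBCL}. It uses real trees, following Morgan--Shalen \cite{MSh} and Otal \cite{Ot}. Both rest on an estimate for the position of a surface along a Margulis tube. Its proof adapts Minsky's method of comparing pleated surfaces which realize disjoint arcs \cite{Mi1}.

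We do not settle the case of compressible boundary. There the end invariants are defined only up to homeomorphisms homotopic to the identity, and the boundary subgroups are no longer surface groups.

\section{Preliminaries}

A pared manifold $(M,P)$ is a compact oriented irreducible $3$--manifold with non-abelian fundamental group, together with a union $P\subset\partial M$ of incompressible annuli and tori, subject to two conditions. Every non-cyclic abelian subgroup of $\pi_1(M)$ is conjugate into the group of a torus of $P$. Every $\pi_1$--injective map of an annulus into $M$ with boundary in $P$ is homotopic into $P$ relative to its boundary. We write $\partial_0M$ for the closure of $\partial M-P$, with the boundary orientation, and always assume that it is non-empty and incompressible. We call $(M,P)$ an $I$--bundle if $M$ is an $I$--bundle and $P$ is the part lying over the boundary of the base. In that case $\iota$ denotes the involution of $\partial_0M$ exchanging the ends of the fibres. See \cite{CM} for pared manifolds and their characteristic submanifolds.

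Let $AH(M,P)$ be the space of conjugacy classes of faithful discrete representations $\rho\colon\pi_1(M)\to PSL_2\mathbf C$ which are parabolic on $P$. Let $N_\rho$ be the quotient manifold and $\ell_\rho$ the translation length. The subset $AH_0(M,P)$ consists of those $\rho$ which are induced by an orientation-preserving homeomorphism from $M-\partial_0M$ to the complement in $N_\rho$ of the cusps belonging to $P$. Convergence always means convergence in $AH(M,P)$; the limit may leave $AH_0(M,P)$.

The end invariant $\nu$ of $\rho\in AH_0(M,P)$ consists of a multicurve on $\partial_0M$, the parabolic locus, and of a hyperbolic structure or an ending lamination on each complementary component. For a compact surface $S$ we put $AH(S)=AH(S\times I,\partial S\times I)$. An element of $AH(S)$ has a top and a bottom end invariant, $\nu^+$ and $\nu^-$. If $S$ is a component of $\partial_0M$, the restriction $\rho|S\in AH(S)$ has top end invariant $\nu|S$, because the part of $N_\rho$ beyond $S$ lifts homeomorphically to the corresponding cover.

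A \emph{curve} is an isotopy class of essential non-peripheral simple closed curves. On each surface $S$ we fix a complete marking $\mu$ and a finite-area hyperbolic metric, with length function $\ell_0$. We write $\CC(W)$ for the curve complex of an essential subsurface $W$, and $\pi_W$, $d_W$ for the subsurface projection and the associated distance \cite{MM}. If $W$ is not an annulus or a pair of pants, the Gromov boundary of $\CC(W)$ is the space $\EL(W)$ of ending laminations. The projections of a sequence of laminations converge to $\beta_0\in\EL(W)$ whenever every Hausdorff limit of the sequence contains $\beta_0$ (Klarreich \cite{Kl}; see \cite[Section 1]{BBCM}).

The projections of an end invariant $\nu$ are those of its end marking. This is made of the parabolic locus, the ending laminations, and a shortest marking for each hyperbolic structure. Let $\ell_\nu(c)$ be $0$ if $c$ is in the parabolic locus, the hyperbolic length if $c$ lies in a component with a hyperbolic structure, and $\infty$ otherwise. Following \cite{BBCL}, we put
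\[ m(c,\nu)=\max\Big\{\sup_{c\subset\partial W}d_W(\nu,\mu),\ \frac1{\ell_\nu(c)}\Big\}. \]
We define $\mna(c,\nu)$ in the same way, omitting the annulus around $c$ from the supremum. Both may be infinite. We call a sequence \emph{bounded} if it is bounded after finitely many terms are discarded.

The annular projection has a sign. Orient $c$, choose a lift $\tilde c\subset\tilde S$ with endpoints $c^\pm$, and write $c$ also for the deck transformation along $\tilde c$. For a point $\xi\ne c^\pm$ at infinity, let $\tau(\xi)$ be the position of its orthogonal projection on $\tilde c$, normalized so that $\tau(c\xi)=\tau(\xi)+1$. If a simple geodesic $l$ has a lift crossing $\tilde c$, with left endpoint $\xi$ and right endpoint $\xi'$, let $\tw_c(l)$ be the integer part of $\tau(\xi')-\tau(\xi)$. This is well defined up to bounded error, and depends on the orientation of $S$ but not on that of $c$. Up to bounded error, $|\tw_c(l)-\tw_c(l')|$ is the distance in the annular complex. We define $\tw_c(\nu)$ using a curve or leaf of the end marking which crosses $c$. The Dehn twist about $c$ which increases $\tw_c$ is denoted by $D_c$. It leaves $\mna(c,\cdot)$ unchanged.

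\begin{lem}\label{disjoint}
If $m(c,\nu_n)\to\infty$ and the curve $d$ crosses $c$, then $m(d,\nu_n)$ is bounded.
\end{lem}

\begin{proof}
Let $n$ be large. If $\ell_{\nu_n}(c)$ is small, then $c$ belongs to the end marking and the claim is clear. Otherwise $d_Y(\nu_n,\mu)$ is large for some $Y$ with $c\subset\partial Y$. As $d_Y(d,\mu)$ is bounded in terms of $i(d,\mu)$, the distance $d_Y(\nu_n,d)$ is large too. So $d$ is not short in $\nu_n$. Behrstock's inequality \cite{Be} says that for overlapping subsurfaces $Y,Z$, one of $d_Y(\nu_n,\partial Z)$ and $d_Z(\nu_n,\partial Y)$ is uniformly bounded. Hence $d_Z(\nu_n,c)$, and with it $d_Z(\nu_n,\mu)$, is uniformly bounded for all $Z$ with $d\subset\partial Z$.
\end{proof}

We shall use the following part of Theorems 1.1 and 1.2 of \cite{BBCL}.

\begin{thm}[Brock--Bromberg--Canary--Lecuire]\label{bbcl}
Let $\sigma_n\to\sigma$ in $AH(S)$. After passing to a subsequence, every curve $c$ satisfies one of the following.
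\begin{enumerate}
\item[(a)] $m(c,\nu_n^+)$ is bounded.
\item[(b)] $m(c,\nu_n^-)$ is bounded.
\item[(c)] Both $\mna(c,\nu_n^\pm)$ are bounded, and there are integers $w$ and $s_n$ with $|s_n|\to\infty$ such that $\tw_c(\nu_n^+)=ws_n+O(1)$ and $\tw_c(\nu_n^-)=(w-1)s_n+O(1)$.
\end{enumerate}
If {\rm(a)} fails, then $\sigma(c)$ is parabolic. Moreover, $\pi_S(\nu_n^+)$ and $\pi_S(\nu_n^-)$ do not converge to a common point of $\EL(S)$ along any further subsequence.
\end{thm}

For $\sigma\in AH(S)$, let $\CC(\sigma,L)$ be the set of curves of length at most $L$. We write $c^*$ for the closed geodesic of $c$, or for its cusp if $\sigma(c)$ is parabolic. A loop lies \emph{above} $c^*$ if it can be pushed arbitrarily far towards the top end without meeting $c^*$. The next statements are Theorem B of \cite{Mi1} and Theorems 1.2 and 1.3 of \cite{BBCM}.

\begin{thm}[Minsky, Brock--Bromberg--Canary--Minsky]\label{bounded}
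Given $\epsilon>0$ and a sufficiently large $L$, there is $D$ such that the following hold for all $\sigma\in AH(S)$.
\begin{enumerate}
\item If $\ell_\sigma(c)\ge\epsilon$, then $|\tw_c(\gamma)-\tw_c(\gamma')|\le D$ for all $\gamma,\gamma'\in\CC(\sigma,L)$ crossing $c$.
\item If $W$ is not an annulus or a pair of pants, then $\pi_W(\CC(\sigma,L))$ is within Hausdorff distance $D$ of a geodesic joining $\pi_W(\nu^-)$ to $\pi_W(\nu^+)$. If $d_W(\nu^-,\nu^+)>D$, the same is true of $\CC(\sigma,L)\cap\CC(W)$.
\item If $\delta\in\CC(\sigma,L)$ crosses $c$ and $\delta^*$ lies above $c^*$, then $d_W(\delta,\nu^+)\le D$ for every $W$ with $c\subset\partial W$, the annulus included.
\end{enumerate}
\end{thm}

We need one consequence of the bilipschitz model. Let $Y$ be a one-holed torus or a four-holed sphere, and let $c,\delta$ be curves in $Y$ which intersect minimally. The triple $(Y,c,\delta)$ is homeomorphic to one of two fixed models. We call the pull-back of a fixed metric on the model a \emph{standard} metric.

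\begin{lem}\label{top}
Given $\epsilon>0$, there are $\epsilon'>0$ and $L$ with the following property. Suppose that $\ell_\sigma(c)<\epsilon'$ and $\ell_{\nu^+}(c)\ge\epsilon$. Then there are a triple $(Y,c,\delta)$ in $S$ and a level surface $F\colon S\to N_\sigma$ lying above $c^*$, such that $F|Y$ is $L$--Lipschitz for a standard metric, and $d_W(\delta,\nu^+)\le L$ whenever $c\subset\partial W$.
\end{lem}

\begin{proof}
By \cite{Mi2,BCM}, the augmented convex core of $N_\sigma$ is uniformly bilipschitz to a model made of blocks and tubes, and $c$ has a tube corresponding to its Margulis region. As $c$ is not in the top parabolic locus, the top of this tube lies in a block.

An internal block has one of finitely many isometry types. It is $Y\times[-1,1]$ with two trenches removed, the lower one along $c$ and the upper one along a curve $\delta$ meeting $c$ minimally. We extend $Y\times\{0\}$ to a level surface $F$, using outside $Y$ a split-level surface adjacent to the block.

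If the block is a boundary block, then $c$ is a base curve of the top end marking. Let $\delta$ be its transversal, and let $Y$ be the component containing $c$ of the complement of the collars of the other base curves. We take $F$ to run along the outer boundary of the block. The geometry of $Y$ is bounded there because $\ell_{\nu^+}(c)\ge\epsilon$.

In both cases $F(\delta)$ has bounded length and lies above $c^*$. It is homotopic to $\delta^*$ through loops of bounded length, and these miss $c^*$ when $\epsilon'$ is small. Theorem \ref{bounded}(3) gives the last assertion.
\end{proof}

The following is contained in the distance estimate for arc complexes \cite[Lemma 7.2, Theorems 5.10 and 13.1]{MSc}.

\begin{thm}[Masur--Schleimer]\label{arcs}
Let $\Delta$ be a boundary component of a compact surface $R$. Consider the graph of essential arcs with both ends on $\Delta$, in which disjoint arcs are adjacent. The distance between two arcs $a,b$ is bounded in terms of $\sup_W d_W(a,b)$, where $W\subset R$ ranges over the non-annular subsurfaces with $\Delta\subset\partial W$.
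\end{thm}

We also need three results of Thurston. The first is from \cite{Th1}, and the others are Theorems 3.3 and 2.2 of \cite{Th2}.

\begin{thm}[Thurston]\label{pleated}
Let $\epsilon>0$.
\begin{enumerate}
\item There is $\epsilon'>0$ such that every $\pi_1$--injective pleated map of $S$ takes the $\epsilon$--thick part into the $\epsilon'$--thick part.
\item Let $\kappa$ be a maximal lamination with finitely many leaves. There is $C$ with the following property. If the closed leaves of $\kappa$ have length at least $\epsilon$ for $\sigma\in AH(S)$, then the pleated surface $Z$ realizing $\kappa$ satisfies $\ell_\sigma(\gamma)\le\ell_Z(\gamma)\le\ell_\sigma(\gamma)+C\ell_0(\gamma)$ for all curves $\gamma$.
\item If $Z_n\in\TT(S)$ converges to a projective lamination, there are measured laminations $\eta_n$ and a constant $C$ with $i(\eta_n,\gamma)\le\ell_{Z_n}(\gamma)\le i(\eta_n,\gamma)+C\ell_0(\gamma)$ for all curves $\gamma$.
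\end{enumerate}
\end{thm}

Finally we recall the theory of degenerations \cite{MSh,Bes,Pa}. Let $\rho_n$ be faithful discrete representations of a finitely generated, torsion-free, non-abelian group, with no convergent subsequence. Then the minimal displacement $K_n$ of a generating set tends to infinity. After rescaling by $K_n$, a subsequence converges to an action on a real tree. This action has no global fixed point, its arc stabilizers are abelian, and its translation lengths are $\lim\ell_{\rho_n}(g)/K_n$.

We call a finitely generated subgroup $G$ \emph{elliptic} if $\ell_{\rho_n}(g)=o(K_n)$ for all $g\in G$. This means that $G$ fixes a point of the tree. For a sequence in $AH(M,P)$ and a component $S$ of $\partial_0M$, Skora's theorem \cite{Sk} gives a measured lamination $\beta$ on $S$, possibly zero, with
\begin{equation}\label{dual}
\ell_{\rho_n}(\gamma)/K_n\longrightarrow i(\beta,\gamma)\qquad\text{for all }\gamma\in\pi_1(S).
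\end{equation}
The next result is Theorem IV.1.2 of \cite{MSh}, applied to this tree.

\begin{thm}[Morgan--Shalen]\label{ms}
Let $J\subset\partial M$ be a compact subsurface containing $P$, such that $\partial M-J$ is incompressible. Let $\Sigma$ be the characteristic submanifold of $(M,\partial M-J)$. If the group of every component of $J$ is elliptic, then so is the group of every component of $M-\Sigma$.
\end{thm}

For any scale $K_n\to\infty$ and points of $\HH^3$, we write $y_n\approx y_n'$ if $d(y_n,y_n')=o(K_n)$. We say that $y_n$ is \emph{almost fixed} by $G$ if $\rho_n(g)y_n\approx y_n$ for all $g\in G$.

\begin{lem}\label{fixed}
A non-abelian elliptic subgroup has an almost fixed sequence, which is unique up to $\approx$.
\end{lem}

\begin{proof}
Suppose that the minimal displacement of its generators is not $o(K_n)$. Rescaling by this displacement gives an action on a tree in which every element has a fixed point but the group has none. This is impossible for a finitely generated group. Two almost fixed sequences which are not $o(K_n)$ apart would give an arc with non-abelian stabilizer in a limit tree at scale $K_n$.
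\end{proof}

\section{The main theorem}

We first give a name to the condition described in the introduction.

\begin{define}
Let $\{\nu_n\}$ be a sequence of end invariants on $\partial_0M$. A curve $c$ on $\partial_0M$ \emph{degenerates} if $m(c,\nu_n)\to\infty$. The sequence is \emph{balanced} if $m(c,\nu_n)$ is bounded for every curve which does not degenerate, and the following hold.
\begin{enumerate}
\item[(B1)] No degenerating curve is a proper power in $\pi_1(M)$ or is homotopic in $M$ into $P$.
\item[(B2)] Let $c_1,\dots,c_k$ be all the degenerating curves in one unoriented free homotopy class of $M$. If $k\ge2$, then every $\mna(c_j,\nu_n)$ is bounded, and there are integers $w_j$ and $s_n$ with
\[ \tw_{c_j}(\nu_n)=w_js_n+O(1),\qquad w_1+\dots+w_k=1. \]
\item[(B3)] If $(M,P)$ is an $I$--bundle and $S$ is a component of $\partial_0M$, then $\pi_S(\nu_n)$ and $\pi_S(\iota\nu_n)$ do not converge to a common point of $\EL(S)$ along any subsequence.
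\end{enumerate}
\end{define}

By Lemma \ref{disjoint}, the degenerating curves are disjoint, and hence finite in number. By a diagonal argument, every sequence has a subsequence in which each $m(c,\nu_n)$ is bounded or tends to infinity.

\begin{thm}\label{main}
Let $(M,P)$ be a pared manifold with $\partial_0M$ incompressible. Let $\{\rho_n\}$ be a sequence in $AH_0(M,P)$ with end invariants $\nu_n$. Then $\{\rho_n\}$ has a subsequence converging in $AH(M,P)$ if and only if $\{\nu_n\}$ has a balanced subsequence.
\end{thm}

For $M=S\times I$, the two boundary components have opposite orientations. So (B2) becomes alternative (c) of Theorem \ref{bbcl}, with $(w_1,w_2)=(w,1-w)$.

Let us outline the proof. The boundary of the Margulis tube of a short curve $c$ is a flat torus, and the two sides of $c$ in $S$ are attached to it at coarsely well-defined places. We shall show that when $\mna(c,\nu_n^+)$ is bounded, these places differ by $\tw_c(\nu_n^+)$ turns around $c$, whether or not the groups converge.

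If the groups converge, the two places are also close to each other. The twisting must then be an integer multiple of the meridian. These integers are local degrees of homotopies, and they add up to $1$ because a compact core has degree $1$ over the geodesic.

If the groups diverge, we obtain a real tree. The same estimate shows that the tree can split only along degenerating curves, and that the points fixed by adjacent pages of $M$ differ by $w_js_n$ turns. Going once around the binding and using $\sum w_j=1$, we find that these points coincide. The tree then has a global fixed point, which is absurd.

\section{Twisting and pleated surfaces}

In this section we work with surface groups and prove the estimates needed for the main theorem. Fix an oriented curve $c$ on $S$. Let $\Xi$ be the set of points $gc^+$ with $g\in\pi_1(S)-\langle c\rangle$. For $\xi=gc^+$ and $\sigma\in AH(S)$, let $\xi_\sigma$ be the image under $\sigma(g)$ of the attracting, or unique, fixed point of $\sigma(c)$.

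Suppose that $\sigma(c)$ is loxodromic, with axis $A$ and complex length $\lambda$, where $|\mathrm{Im}\,\lambda|\le\pi$. Use cylindrical coordinates about $A$. The metric is $dr^2+\cosh^2r\,ds^2+\sinh^2r\,d\theta^2$, and $\sigma(c)$ adds $\lambda$ to $s+i\theta$. Put
\[ u=\frac{s+i\theta}{\lambda},\qquad h=|\lambda|\sinh r,\qquad\omega=\frac{2\pi i}{\lambda}. \]
The function $u$ is defined off $A$, modulo $\omega\mathbf Z$. If $\sigma(c)$ is parabolic, we normalize it to be $z\mapsto z+1$ in the upper half space and put $u(z,t)=z$ and $h(z,t)=1/t$. Then $u$ is single valued, and all precautions below about avoiding $A$ or $c^*$ can be ignored.

We use these functions only when $\ell_\sigma(c)$ is small. Then $\lambda$ is small too. Indeed, by Theorem \ref{pleated}(1), the boundary of the collar of $c$ on a pleated surface realizing $c$ provides a point which is far from $A$ and is moved a bounded distance by $\sigma(c)$.

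We have $|du|\le1/h$, and $h''\ge h$ along geodesics. So $h$ grows at least like a hyperbolic cosine away from its minimum on a geodesic segment. Integrating, we obtain:
\begin{equation}\label{var}
u\text{ varies by at most }\pi/\epsilon\text{ along any geodesic segment on which }h\ge\epsilon.
\end{equation}
Outside the unit neighbourhood of $A$, the function $h(x)$ is comparable to $\sinh\frac12d(x,\sigma(c)x)$. Fix a small $\epsilon_0>0$ and let $U=\{h\le\epsilon_0\}$. This set is convex. By Margulis' lemma it is disjoint from $\sigma(g)U$ for $g\notin\langle c\rangle$. Also $d(x,U)\le d(x,\sigma(c)x)+O(1)$. The nearest point projection to $U$ preserves $u$, and the distance between two points of $\partial U$ is at most a constant times the difference of their values of $u$.

By a \emph{surface} in $N_\sigma$ we mean a map $f\colon S\to N_\sigma$ inducing $\sigma$ and sending $\partial S$ into the cusps. Homotopies will keep $\partial S$ in the cusps. If $f$ misses $c^*$, then $u\circ\tilde f$ has a single-valued branch on $\tilde S$. For $\xi\in\Xi$, let $u_f(\xi)$ be the limit of this branch along a ray tending to $\xi$. The function $u_f$ is defined up to adding a multiple of $\omega$, and $u_f(\xi)\equiv u(\xi_\sigma)$ modulo $\omega$. We orient $S\times I$ so that a homotopy from a level surface below $c^*$ to one above $c^*$ has degree $1$ over $c^*$.

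\begin{lem}\label{degree}
There is a universal sign $\varepsilon$ with the following property. Let $f,f'$ be surfaces missing $c^*$, and let $H$ be a homotopy from $f$ to $f'$ of degree $w$ over $c^*$. Then $u_{f'}-u_f$ is constant on each side of $\tilde c$. Its value on the left exceeds its value on the right by $\varepsilon w\omega$.
\end{lem}

\begin{proof}
Make $H$ transverse to $c^*$. Then $\tilde H^{-1}(A)$ is an oriented $1$--manifold in $\tilde S\times I$. Its quotient by $\langle c\rangle$ is compact, and is homologous to $w$ times the core of the annular cover.

Let $l$ be a line joining two points of $\Xi$. The variations of $\theta$ along $\tilde f'(l)$ and $\tilde f(l)$ differ by $2\pi$ times the intersection number of $l\times I$ with $\tilde H^{-1}(A)$. This number is $0$ if the endpoints of $l$ are on the same side of $\tilde c$. Otherwise it is $\pm w$, with a sign depending only on the direction in which $l$ crosses $\tilde c$.
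\end{proof}

We write $u^+$ and $u^-$ for $u_f$ when $f$ is a level surface lying above or below $c^*$ respectively.

\begin{lem}\label{lipschitz}
Let $Y\subset S$ be an essential subsurface in which $c$ is non-peripheral. Suppose that $\ell_{\sigma_n}(c)\to0$. Let $f_n$ be surfaces in $N_{\sigma_n}$ which miss $c^*$ and are uniformly Lipschitz on $Y$. Then $u_{f_n}(\xi)-u_{f_n}(\xi')$ is bounded for any fixed $\xi,\xi'\in\Xi\cap\pi_1(Y)c^+$.
\end{lem}

\begin{proof}
Conjugating and passing to subsequences, we may assume that $\tilde f_n|\tilde Y$ and $\sigma_n|\pi_1(Y)$ converge. The limit representation is faithful and discrete, and we may assume that it sends $c$ to $z\mapsto z+1$.

Join $\xi$ to $\xi'$ by a line $l$ in $\tilde Y$. Every point of $\tilde f_n(l)$ is moved a bounded distance by one of two fixed conjugates of $c$, neither of which fixes $\infty$ in the limit. Hence the paths $\tilde f_n(l)$ do not accumulate at $\infty$, and they lie in a fixed Euclidean half ball. This half ball is convex, and $h$ is bounded below on it for large $n$. Now apply (\ref{var}).
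\end{proof}

A \emph{left arc} is an essential arc, in the surface obtained by cutting $S$ along $c$, with both ends on the left side of $c$. A lift of an oriented left arc starting on $\tilde c$ ends on some $g\tilde c$. We call $gc^+\in\Xi$ a \emph{left point} of the arc. Right arcs and right points are defined likewise. The next proposition is the central estimate. It does not assume convergence.

\begin{prop}\label{twist}
Let $\sigma_n\in AH(S)$. Suppose that $\ell_{\sigma_n}(c)\to0$ and that $\mna(c,\nu_n^+)$ is bounded. Then for any fixed left point $\xi^L$ and right point $\xi^R$,
\[ u_n^+(\xi^L)-u_n^+(\xi^R)=\tw_c(\nu_n^+)+O(1). \]
The same holds with $-$ in place of $+$.
\end{prop}

\begin{proof}
Put $\phi_n=u_n^+-\tau$. We first show that $\phi_n$ changes by a uniformly bounded amount between the left points of disjoint arcs. We omit the index $n$ for the moment.

Let $a,a'$ be disjoint oriented left arcs, which may be the two orientations of one arc. Spin their ends around $c$ in the positive direction. Extend the result to a maximal lamination with finitely many leaves whose only closed leaf is $c$. Let $f\colon Z\to N_\sigma$ be the pleated surface realizing it; if $\sigma(c)$ is parabolic, $Z$ has a node at $c$. Let $E$ be the collar of $c$ in $Z$ whose boundary curves have a fixed small length, chosen so that its lift $\tilde E$ about $\tilde c$ is mapped into $U$.

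By Theorem \ref{pleated}(1), the set $f(Z-E)$ misses $c^*$, and $h$ is uniformly bounded below on $\tilde f(\partial\tilde E)$. So $u$ changes by a bounded amount along one turn of either boundary curve of $E$. This amount is congruent to $1$ modulo $\omega$, and $\omega$ is large, so it equals $1$. The two curves $f(\partial E)$ are therefore homotopic in $(U-A)/\langle\sigma(c)\rangle$. Using this homotopy, we redefine $f$ on $E$ and obtain a surface $f'$ missing $c^*$. By Lemma \ref{degree}, $u^+-u_{f'}$ is constant on the left side. In particular $u^+(c\xi)=u^+(\xi)+1$ there, so that $\phi$ takes the same value at all left points of an oriented arc.

Choose left points $\xi,\xi'$ of $a,a'$ with $\tau(\xi)\le\tau(\xi')<\tau(\xi)+1$. The leaves from $c^+$ to $\xi$, $\xi'$ and $c\xi$ cross the left boundary of $\tilde E$ at points $y$, $y'$ and $cy$, in this order. Hence $u(\tilde f(y))-u(\tilde f(y'))$ is bounded. The ray from $y$ to $\xi$ is mapped by $\tilde f$ to a geodesic ray along which $h$ increases, so $u$ varies boundedly along it by (\ref{var}). Passing to $f'$ changes this ray only inside a translate of $U$, which is convex and misses $A$. The same applies to $y'$ and $\xi'$. Thus $u^+(\xi)-u^+(\xi')$ is uniformly bounded, and so is $\phi(\xi)-\phi(\xi')$. The argument for right arcs is identical.

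Next, take $(Y_n,c,\delta_n)$ and $F_n$ from Lemma \ref{top}. Let $b_n^L$ and $b_n^R$ be the left and right arcs contained in $Y_n$. Choose a lift of $\delta_n$ crossing $\tilde c$. Choose points $\zeta_n^L$ and $\zeta_n^R$ of these two arcs, each lying between the corresponding endpoint of that lift and its image under $c$. Since $\delta_n$ is close to $\nu_n^+$ in the annular complex,
\[ \tau(\zeta_n^R)-\tau(\zeta_n^L)=\tw_c(\nu_n^+)+O(1). \]
Up to homeomorphism, there are only finitely many configurations $(Y_n,c,\delta_n,\zeta_n^L,\zeta_n^R)$. The level surface $F_n$ lies above $c^*$, so it computes $u_n^+$. After a change of marking, Lemma \ref{lipschitz} therefore shows that $u_n^+(\zeta_n^L)-u_n^+(\zeta_n^R)$ is bounded. Hence
\[ \phi_n(\zeta_n^L)-\phi_n(\zeta_n^R)=\tw_c(\nu_n^+)+O(1). \]

Finally, let $a^L$ be the arc of $\xi^L$, and let $W$ be a non-annular subsurface having the left side of $c$ in its boundary. Consecutive terms of the list $a^L,\mu,\nu_n^+,\delta_n,b_n^L$ have uniformly close projections to $\CC(W)$. By Theorem \ref{arcs}, $a^L$ and $b_n^L$ are joined by a chain of boundedly many left arcs, each disjoint from the next. The first part of the proof gives $\phi_n(\xi^L)=\phi_n(\zeta_n^L)+O(1)$, and similarly on the right. As $\tau(\xi^L)$ and $\tau(\xi^R)$ are constants, the formula follows. The proof for the bottom end is the same.
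\end{proof}

For the rest of this section, let $\sigma_n\in AH(S)$ satisfy (\ref{dual}) for some $K_n\to\infty$ and some measured lamination $\beta$, possibly zero.

\begin{lem}\label{minimal}
Let $\beta_0$ be a component of $\beta$ which is not a closed curve, and let $W$ be its supporting surface. Then $\pi_W(\nu_n^+)$ converges to $|\beta_0|\in\EL(W)$. In particular, $\mna(c,\nu_n^+)\to\infty$ for every curve $c$ in $\partial W$.
\end{lem}

\begin{proof}
Take a maximal lamination with finitely many leaves, whose only closed leaf crosses $\beta$. The length of this leaf tends to infinity. Let $Z_n$ be the pleated surface realizing the lamination. By Theorem \ref{pleated}(2), $\ell_{Z_n}/K_n\to i(\beta,\cdot)$. So Theorem \ref{pleated}(3) gives laminations $\eta_n$ with $\eta_n/K_n\to\beta$ and
\begin{equation}\label{lower}
i(\eta_n,\gamma)\le\ell_{Z_n}(\gamma)\le\ell_{\sigma_n}(\gamma)+C\ell_0(\gamma).
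\end{equation}

Let $p_n$ be a pants decomposition of bounded length on $Z_n$. Then $i(\eta_n/K_n,p_n)\to0$, so no Hausdorff limit of $p_n$ crosses $\beta_0$ transversely. Every $p_n$ meets $\beta_0$, so every Hausdorff limit contains $\beta_0$. Thus $\pi_W(p_n)\to|\beta_0|$. By Theorem \ref{bounded}(2), $\pi_W(p_n)$ lies uniformly close to a geodesic joining $\pi_W(\nu_n^-)$ to $\pi_W(\nu_n^+)$.

Suppose that a subsequence of $\pi_W(\nu_n^+)$ avoids a neighbourhood of $|\beta_0|$. By hyperbolicity, these geodesics then meet a fixed bounded set, and their lengths tend to infinity. By Theorem \ref{bounded}(2) again, there are curves $v_n$ in a bounded subset of $\CC(W)$ with $\ell_{\sigma_n}(v_n)$ bounded.

Pass to a subsequence so that $v_n/\ell_0(v_n)$ converges to a measured lamination $v$ in $W$. Its support is not $|\beta_0|$, since $v_n$ stays bounded in $\CC(W)$. Hence $i(\beta,v)>0$. Dividing (\ref{lower}) for $\gamma=v_n$ by $\ell_0(v_n)$, we find that the left side tends to infinity while the right side is bounded. This is a contradiction.
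\end{proof}

The next lemma carries Proposition \ref{twist} over to the scale $K_n$. It makes no assumption on the length of $c$.

\begin{lem}\label{turn}
Suppose that $\mna(c,\nu_n^+)$ is bounded, and put $t_n=\tw_c(\nu_n^+)$. Let $Q^L$ and $Q^R$ be pairs of pants adjacent to $c$ on the left and on the right, whose interiors miss $\beta$. Let $G^L$ and $G^R$ be the stabilizers of their lifts adjacent to $\tilde c$. If $y_n^L$ and $y_n^R$ are almost fixed by $G^L$ and $G^R$ respectively, then
\[ y_n^L\approx\sigma_n(c)^{t_n}y_n^R. \]
\end{lem}

\begin{proof}
Let $a^L\subset Q^L$ be the left arc, and let $\xi^L=g^Lc^+$ be one of its left points, with $g^L\in G^L$. Define $a^R$, $\xi^R$ and $g^R$ in the same way. By passing to subsequences, it is enough to treat two cases.

Suppose first that $\ell_{\sigma_n}(c)\to0$. Let $x_n^L$ and $x_n^R$ be the nearest point projections to $U=U_n$ of $\xi^L_{\sigma_n}$ and $\xi^R_{\sigma_n}$. By Proposition \ref{twist}, $d(x_n^L,\sigma_n(c)^{t_n}x_n^R)$ is bounded. The convex set $\sigma_n(g^L)U$ misses $U$, so its projection to $U$ has bounded diameter by (\ref{var}). The closure of this projection contains $x_n^L$. Since the projection is $1$--Lipschitz,
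\[ d(y_n^L,x_n^L)\le d(y_n^L,U)+d(y_n^L,\sigma_n(g^L)U)+O(1). \]
The right side is $o(K_n)$, because $y_n^L$ is almost fixed by $c$ and $g^L$. Likewise $y_n^R\approx x_n^R$, which proves the lemma in this case.

Suppose next that $\ell_{\sigma_n}(c)\ge\epsilon>0$. Let $f_n\colon Z_n\to N_{\sigma_n}$ realize a fixed maximal lamination with finitely many leaves whose only closed leaf is $c$. By Theorem \ref{pleated}(2), the boundary curves of $Q^L$ have length $o(K_n)$ on $Z_n$. As $\ell_{Z_n}(c)\ge\epsilon$, the hexagon formulae show that the orthogonal geodesic representative of $a^L$ has length $o(K_n)$ as well. The foot of its lift on $\tilde c$ is therefore almost fixed by $G^L$.

Let $q_n$ denote the orthogonal projection to $\tilde c$ in $\tilde Z_n$. The foot just mentioned is within $\ell_{Z_n}(c)$ of $q_n(\xi^L)$, since $g^L\tilde c$ is disjoint from its image under $c$. By Lemma \ref{fixed}, $y_n^L\approx\tilde f_nq_n(\xi^L)$, and similarly $y_n^R\approx\tilde f_nq_n(\xi^R)$.

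Since $\ell_{Z_n}(c)\ge\epsilon$, some curve $\gamma_n$ of bounded length on $Z_n$ crosses $c$. Since $\ell_{\nu_n^+}(c)$ is bounded below, there is also a curve of bounded $\sigma_n$--length which crosses $c$ with twisting $t_n+O(1)$. It is either a curve of the end marking or a curve approximating an ending lamination. By Theorem \ref{bounded}(1), $\tw_c(\gamma_n)=t_n+O(1)$.

Hence $\gamma_n$ has a lift whose left endpoint lies between $c^{-C}\xi^L$ and $c^C\xi^L$, and whose right endpoint lies between $c^{t_n-C}\xi^R$ and $c^{t_n+C}\xi^R$, for a constant $C$. The projections of two crossing geodesics to each other have equal lengths. The projection of $\tilde c$ to this lift has length at most $\ell_{Z_n}(\gamma_n)$, because $c$ is simple. So the two endpoints have boundedly close images under $q_n$. It follows that
\[ d\big(q_n(\xi^L),c^{t_n}q_n(\xi^R)\big)\le2C\ell_{Z_n}(c)+O(1)=o(K_n). \]
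Applying the $1$--Lipschitz map $\tilde f_n$ completes the proof.
\end{proof}

\begin{cor}\label{leaf}
If $c$ is a closed leaf of $\beta$, then $m(c,\nu_n^+)\to\infty$.
\end{cor}

\begin{proof}
Otherwise $m(c,\nu_n^+)$ is bounded along a subsequence. By Lemma \ref{minimal}, $c$ does not bound the supporting surface of a non-closed component of $\beta$. So there are pairs of pants as in Lemma \ref{turn}, and their groups are elliptic. As $t_n$ is bounded, that lemma gives $y_n^L\approx y_n^R$. Then $G^L$ and $G^R$ generate an elliptic group. But this group contains elements whose axes cross $\tilde c$, and these have positive intersection number with $\beta$.
\end{proof}

\section{Proof of the main theorem}

We prove the two implications separately.

\begin{prop}\label{necessary}
If $\rho_n$ converges to $\rho$, then $\{\nu_n\}$ has a balanced subsequence.
\end{prop}

\begin{proof}
Pass to a subsequence in which every $m(c,\nu_n)$ is bounded or tends to infinity, and the conclusions of Theorem \ref{bbcl} hold for every restriction $\rho_n|S$. If $(M,P)$ is an $I$--bundle, the bottom end invariant of $\rho_n|S$ is $\iota\nu_n$, so (B3) holds.

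Let $c$ be a degenerating curve, lying on a component $S$. Then $\rho(c)$ is parabolic. Write $c$ as a power of a primitive element $g\in\pi_1(M)$. There are only finitely many degenerating curves, so we may pass to further subsequences freely. Thus we may assume that $\rho_n(g)$ is parabolic for all $n$ or loxodromic for all $n$.

Suppose that it is parabolic. Then $c$ is in the top or the bottom parabolic locus of $\rho_n|S$. If it were in the bottom one infinitely often, alternatives (b) and (c) of Theorem \ref{bbcl} would fail, and $c$ would not degenerate. So $c$ is in the parabolic locus of $\nu_n$ for large $n$. The same holds for every degenerating curve homotopic to $c$. The curves of a parabolic locus generate the groups of distinct cusps, none of which belongs to $P$. Hence $c$ satisfies (B1), and it is the only degenerating curve in its class.

Now suppose that $\rho_n(g)$ is loxodromic. Then $g$ is not homotopic into $P$, and the length of its geodesic $g^*$ tends to $0$. Let $c_1,\dots,c_k$ be all the closed curves on $\partial_0M$ which are primitive in their surfaces $S_j$ and are homotopic in $M$ to powers of $g$. They are accidental parabolics for the limits $\rho|S_j$, so they are simple and finite in number. They lift to disjoint simple closed curves on the boundary of the cover of $M$ with group $\langle g\rangle$. A compact core of this cover containing these lifts is a solid torus, so the lifts are parallel. Hence, suitably oriented, the $c_j$ all represent the same power $g^p$, with $p\ge1$.

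Since $\rho_n$ converges, it is induced by uniformly Lipschitz maps $f_n\colon M\to N_{\rho_n}$ sending $P$ into the cusps. For large $n$, the image of $f_n$ misses $g^*$. Let $e_n\colon M\to N_{\rho_n}$ be an orientation-preserving embedding which induces $\rho_n$, sends $P$ into the cusps, and has $g^*$ in the interior of its image. Choose a homotopy $H$ from $f_n$ to $e_n$ keeping $P$ in the cusps. Over a point of $g^*$, the map $f_n$ has degree $0$ and $e_n$ has degree $1$. So the degrees of the restrictions $H|S\times I$, taken over all components $S$ of $\partial_0M$, add up to $1$.

Lift $H|S\times I$ to the cover $N_{\rho_n|S}$. Its degree is constant along each component of the preimage of $g^*$. It vanishes on the non-compact components, since these leave every compact set. The compact components are the geodesics $c_j^*$ with $S_j=S$, and each covers $g^*$ exactly $p$ times. Writing $w_{j,n}$ for the degree over $c_j^*$, we obtain
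\[ p\,(w_{1,n}+\dots+w_{k,n})=1. \]
Therefore $p=1$, which proves (B1), and the $w_{j,n}$ add up to $1$.

Let $\nu_n^\pm$ be the end invariants of $\rho_n|S_j$. The number $\omega_n=2\pi i/\lambda(\rho_n(g))$ does not depend on $j$, and $|\omega_n|\to\infty$. The lift of $e_n|S_j$ is a level surface above $c_j^*$. So a homotopy from the lift of $f_n|S_j$ to a level surface below $c_j^*$ has degree $w_{j,n}-1$. Combining Lemmas \ref{degree} and \ref{lipschitz} with Proposition \ref{twist}, we get
\begin{align}
\tw_{c_j}(\nu_n^+)&=\varepsilon w_{j,n}\omega_n+O(1)&&\text{if }\mna(c_j,\nu_n^+)\text{ is bounded},\label{plus}\\
\tw_{c_j}(\nu_n^-)&=\varepsilon(w_{j,n}-1)\omega_n+O(1)&&\text{if }\mna(c_j,\nu_n^-)\text{ is bounded}.\label{minus}
\end{align}
Consider the alternatives of Theorem \ref{bbcl} for $c_j$. In case (a), $w_{j,n}=0$ for large $n$. In case (b), $w_{j,n}=1$. In case (c), subtracting the two formulae gives $s_n=\varepsilon\omega_n+O(1)$, and then $w_{j,n}=w$. So $w_{j,n}$ is eventually a constant $w_j$, and $c_j$ degenerates if and only if $w_j\ne0$.

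Suppose that at least two of the $c_j$ degenerate. Since $\sum w_j=1$, some $w_j$ is neither $0$ nor $1$, and case (c) holds for that curve. Hence there are integers $s_n$ with $s_n=\varepsilon\omega_n+O(1)$. By (\ref{plus}), condition (B2) will follow once $\mna(c_j,\nu_n^+)$ is known to be bounded for every $j$. Only the curves in case (b) remain to be checked.

For these we change the marking, as in \cite{AC,BBCL}. Conjugate so that the representations $\rho_n$ converge. The element $\rho_n(g)^{s_n}$ preserves $h$ and changes $u$ by a bounded amount modulo $\omega_n$. At a fixed base point, $h$ is bounded above and below. So this element moves the base point a bounded distance. Consequently the representations $(\rho_n|S_j)\circ(D_{c_j}^{s_n})_*$ are bounded, and have a convergent subsequence. Their end invariants are $D_{c_j}^{-s_n}\nu_n^\pm$. For this new sequence alternative (b) fails, since the bottom twisting is now unbounded. Each of the other two alternatives bounds $\mna(c_j,\nu_n^+)$ along a subsequence. This proves (B2).
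\end{proof}

\begin{prop}\label{sufficient}
If $\{\nu_n\}$ is balanced, then $\{\rho_n\}$ has a convergent subsequence.
\end{prop}

\begin{proof}
Suppose not. Pass to a subsequence converging to an action on a real tree. We obtain $K_n\to\infty$ and a measured lamination $\beta$ on $\partial_0M$ satisfying (\ref{dual}), and $\pi_1(M)$ is not elliptic. The groups of the components of $P$ are elliptic.

We first show that every component of $\beta$ is a closed curve. Suppose that $\beta_0$ is not, and let $W$ be its supporting surface. By Theorem \ref{ms} with $J=P$, the surface $W$ lies, up to isotopy, in the characteristic submanifold of $(M,\partial_0M)$. As $W$ is not an annulus, it lies in the horizontal boundary of an $I$--bundle component $B$. The involution $\iota_B$ of this horizontal boundary preserves free homotopy classes in $M$. By (\ref{dual}), it preserves intersection numbers with $\beta$. So $\iota_B\beta_0$ is also a component of $\beta$.

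Suppose that a component $c$ of $\partial W$ is non-peripheral in $\partial_0M$. By Lemma \ref{minimal}, $\mna(c,\nu_n)\to\infty$. By (B1), $\iota_Bc$ is non-peripheral, so it too degenerates by Lemma \ref{minimal}. By (B2), $\iota_Bc$ must be isotopic to $c$ in $\partial_0M$. The vertical annulus from $c$ to $\iota_Bc$ is essential, so its lift joins two different components of the preimage of $\partial_0M$. These components are then related by an element outside $\langle c\rangle$ which conjugates $c$ to $c^{\pm1}$. In a torsion-free Kleinian group, such an element commutes with $c$. So $c$ is a proper power or is homotopic into a torus of $P$, contradicting (B1).

Thus $W$ is a whole component of $\partial_0M$, and for the same reason so is $\iota_BW$. The vertical boundary of $B$ is then parallel into $P$, by the definition of a pared manifold. Hence $(M,P)$ is an $I$--bundle. By Lemma \ref{minimal}, both $\pi_W(\nu_n)$ and $\pi_W(\iota\nu_n)$ converge to $|\beta_0|$, contradicting (B3).

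So $\beta$ is a weighted multicurve, possibly empty. Its leaves degenerate, by Corollary \ref{leaf}. Let $\mathsf C$ be the set of all degenerating curves which are homotopic in $M$ to leaves of $\beta$. It is a multicurve by Lemma \ref{disjoint}. Let $J$ be the complement in $\partial M$ of an open annular neighbourhood of $\mathsf C$ and of open collars of $\partial P$ in $\partial_0M$. Every component of $J$ has elliptic group.

Since $\partial M-J$ consists of annuli, (B1) shows that the characteristic submanifold of $(M,\partial M-J)$ has the following components. There are neighbourhoods of components of $P$. In addition, each free homotopy class containing $k\ge2$ curves of $\mathsf C$ gives a solid torus $V$, which meets $\partial M$ in $k$ longitudinal annuli around these curves. For a class containing one curve, we let $V$ be a regular neighbourhood of its annulus; removing it does not change the complement up to isotopy. Call the components of the complement of all the $V$ the \emph{pages}. By Theorem \ref{ms}, the group of every page is elliptic.

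If $\mathsf C$ is empty, the only page is $M$, and we have a contradiction. Otherwise consider one of the solid tori $V$, with core $g$. Orient its curves $c_1,\dots,c_k$ parallel to $g$, and number them cyclically from left to right on $\partial V$. Let $\tilde V$ be the lift of $V$ invariant under $g$. Its frontier consists of $k$ strips. The $j$-th strip joins the right side of $\tilde c_j$ to the left side of $\tilde c_{j+1}$, and borders a lift of a page. Let $y_{j,n}$ be almost fixed by the stabilizer of this lift, indices being taken modulo $k$.

Choose pairs of pants adjacent to $c_j$ with interiors disjoint from $\mathsf C$. In the notation of Lemma \ref{turn} for $c_j$, the sequence $y_{j-1,n}$ is almost fixed by $G^L$, and $y_{j,n}$ is almost fixed by $G^R$.

We claim that $y_{j-1,n}\approx y_{j,n}$ for all $j$. This is trivial if $k=1$. If $k\ge2$, then (B2) allows us to apply Lemma \ref{turn} to every $c_j$. Since $g$ almost fixes every $y_{j,n}$, bounded errors in the exponents do not matter, and we get
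\[ y_{j-1,n}\approx\rho_n(g)^{w_js_n}y_{j,n}\qquad(j=1,\dots,k). \]
Composing these relations around the cycle and using $\sum w_j=1$, we find that $y_{j,n}\approx\rho_n(g)^{s_n}y_{j,n}$. Hence $y_{j,n}\approx\rho_n(g)^{w_js_n}y_{j,n}$, and the claim follows.

For every $j$, therefore, $G^L$ and $G^R$ generate an elliptic group. As in the proof of Corollary \ref{leaf}, this means that no $c_j$ is a leaf of $\beta$. This contradicts the definition of $\mathsf C$.
\end{proof}

Propositions \ref{necessary} and \ref{sufficient} together prove Theorem \ref{main}.

\section{Divergence in the Thurston compactification}

We now return to the setting of \cite{Oh2}. Suppose that the end invariants have empty parabolic locus. On each component $S$ of $\partial_0M$, an end invariant is then a point of $\TT(S)$ or an ending lamination. In the second case we give it a transverse measure. Thus it is a point of the product $\overline{\TT}(\partial_0M)$ of the Thurston compactifications of the spaces $\TT(S)$.

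For $\chi\in\overline{\TT}(\partial_0M)$, let $|\chi|$ be the union of the supports of those coordinates which are laminations. Let $\mathsf C(\chi)$ be the set of closed leaves of $|\chi|$. Let $\mathsf B(\chi)$ be the set of non-peripheral boundary curves of the supporting surfaces of its other components. We call $\chi$ \emph{obstructed} if one of the following holds.
\begin{enumerate}
\item[(O1)] Some curve of $\mathsf B(\chi)\cup\mathsf C(\chi)$ is a proper power in $\pi_1(M)$ or is homotopic into $P$.
\item[(O2)] Some curve of $\mathsf B(\chi)$ is homotopic in $M$ to a different curve of $\mathsf B(\chi)\cup\mathsf C(\chi)$.
\item[(O3)] $(M,P)$ is an $I$--bundle, $\iota|\chi|=|\chi|$, and $|\chi|$ contains an element of $\EL(S)$ for a component $S$ of $\partial_0M$.
\end{enumerate}

\begin{cor}\label{thurston}
Let $(M,P)$ be a pared manifold with $\partial_0M$ incompressible, and let $\chi\in\overline{\TT}(\partial_0M)$. If $\chi$ is obstructed, then no sequence in $AH_0(M,P)$ whose end invariants converge to $\chi$ has a convergent subsequence. If $\chi$ is not obstructed, then there is a convergent sequence of geometrically finite groups in $AH_0(M,P)$ whose Ahlfors--Bers coordinates converge to $\chi$.
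\end{cor}

The main theorem of \cite{Oh2} is case (O3) for $M=S\times I$. The rest of the corollary for $S\times I$ is essentially contained in \cite{Oh3} and \cite{BBCL}.

\begin{proof}
Let $\nu_n\to\chi$. We claim that $\pi_W(\nu_n)$ converges to each non-closed component of $|\chi|$, where $W$ is its supporting surface, and that every closed leaf degenerates.

Where the $\nu_n$ are hyperbolic structures, this follows from Lemma \ref{minimal} and Corollary \ref{leaf}, applied to Fuchsian groups. Where they are ending laminations, their Hausdorff limits contain the support of the limit. This gives the first assertion. It also shows that they cross each closed leaf at angles tending to $0$, so that the twisting tends to infinity.

Thus all the curves of $\mathsf B(\chi)\cup\mathsf C(\chi)$ degenerate, and $\mna(c,\nu_n)\to\infty$ for $c\in\mathsf B(\chi)$. So (O1), (O2) and (O3) violate (B1), (B2) and (B3) respectively, along every subsequence. Theorem \ref{main} gives the first statement.

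Suppose now that $\chi$ is not obstructed. On components where $\chi$ is a hyperbolic structure, we keep that structure fixed. On the others, represent $\chi$ by $\chi'+\sum a_cc$, where $c$ runs over $\mathsf C(\chi)$ and $\chi'$ has no closed leaves. For each free homotopy class of $M$ containing $k\ge2$ curves of $\mathsf C(\chi)$, give these curves the integers $w_c=k,-1,\dots,-1$. By (O2), none of them lies in $\mathsf B(\chi)$. For all the other closed leaves put $w_c=1$.

Choose a hyperbolic structure $X$ with $\ell_X(c)=a_c/|w_c|$ for all $c\in\mathsf C(\chi)$. Let $X_n$ be obtained from $X$ by the earthquake along $n\chi'$, of the same handedness as the twists $D_c$, followed by $\prod D_c^{nw_c}$. Here $D_c^{nw_c}$ acts as a left or right earthquake along $na_cc$.

We check that $X_n\to\chi$. We use the standard estimate that, after a left or right earthquake along $\eta$, the length of a curve $\gamma$ differs from $i(\eta,\gamma)$ by at most its original length. It shows that $\ell_{X_n}/n$ is bounded on each curve. Let $i(\beta,\cdot)$ be a subsequential limit. It vanishes on $\mathsf C(\chi)$ and agrees with $i(\chi',\cdot)$ on curves disjoint from $\mathsf C(\chi)$. So $\beta=\chi'+\sum b_cc$ for some $b_c\ge0$.

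For each $c$, choose a curve $\delta_c$ crossing $c$ and no other closed leaf. If $c\notin\mathsf B(\chi)$, which includes the case $w_c<0$, choose it disjoint from $\chi'$ as well. The earthquakes affecting $\delta_c$ then all have the same handedness, and the estimate applied to $\delta_c$ gives $b_c=a_c$. Hence $X_n\to\chi$.

It remains to check that $\{X_n\}$ is balanced. The curves of $\mathsf B(\chi)\cup\mathsf C(\chi)$ degenerate. We show that $m(d,X_n)$ is bounded for every other curve $d$. If $d$ crosses one of them, this is Lemma \ref{disjoint}. If $d$ lies in a component of the complement of the closed leaves and supporting surfaces, then $d$ and some curve crossing it have constant length, which suffices.

In the remaining case, $d$ is non-peripheral in a supporting surface $W$. As $\pi_W(X_n)$ converges to a point at infinity, $d$ is not short for large $n$. Let $Y$ be a subsurface with $d\subset\partial Y$. If $Y\not\subset W$, Behrstock's inequality bounds $d_Y(X_n,\partial W)$. If $Y\subset W$, fix a large $n_0$. For $n\ge n_0$, the geodesics from $\pi_W(X_{n_0})$ to $\pi_W(X_n)$ stay far from $d$, and the bounded geodesic image theorem \cite{MM} bounds $d_Y(X_{n_0},X_n)$. These bounds are independent of $Y$, so $m(d,X_n)$ is bounded.

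Condition (B1) now holds because (O1) fails. Since (O2) fails, (B2) concerns only closed leaves $c\notin\mathsf B(\chi)$. For such a leaf, $c$ and $\delta_c$ have constant lengths on $D_c^{-nw_c}X_n$. So $\mna(c,X_n)$ is bounded and $\tw_c(X_n)=w_cn+O(1)$, and (B2) holds with $s_n=n$. Finally, $\pi_S(X_n)$ is bounded unless $|\chi|\cap S$ belongs to $\EL(S)$, in which case it converges to that lamination. So (B3) holds because (O3) fails.

By Theorem \ref{main}, the groups with Ahlfors--Bers coordinates $X_n$ have a convergent subsequence. This completes the proof.
\end{proof}

\end{document}
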